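\documentclass[final,leqno]{siamltex}
\usepackage{amsmath,amsfonts,amssymb}

\title{Convergence of a Finite Element Front Tracking Method for
Grain Boundary Motion through Topological Changes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\vx}{\vec{x}}
\newcommand{\vX}{\vec{X}}
\newcommand{\vV}{\vec{V}}
\newcommand{\vH}{\vec{H}}
\newcommand{\vT}{\vec{T}}
\newcommand{\vF}{\vec{F}}
\newcommand{\vtau}{\vec{\tau}}
\newcommand{\vnu}{\vec{\nu}}
\newcommand{\vxi}{\vec{\xi}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ds}{\,{\rm d}s}
\newcommand{\dt}{\,{\rm d}t}
\newcommand{\dd}{\,{\rm d}}
\def\epsilon{\varepsilon}

\begin{document}
\maketitle

\begin{abstract}
We analyse a front tracking method for the motion by curvature of planar networks of grain
boundaries. A time step consists of one linear parametric finite element problem, the removal of
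overlaps, and local changes of topology. We start from an arbitrary partition of finite perimeter and
assume nothing about the solution or about the quality of the meshes. We prove that a subsequence of
the approximations converges, for all times, to an integral Brakke flow whose grains move with the
curvature as normal velocity and whose junction angles are multiples of $60^\circ$ at almost every
time. As long as a classical solution exists, the whole sequence converges to it.
\end{abstract}

\section{Introduction} \label{sec:1}

We are concerned with the computation of grain growth in the plane. The unknowns are grains
$E_1(t),\dots,E_N(t)$, $t\ge0$, which partition $\bR^2$ and whose boundaries form a network
$\Gamma(t)$ satisfying
\begin{subequations}\label{flow}
\begin{alignat}{2}
v&=\kappa &&\qquad\mbox{on }\Gamma(t),\label{flowa}\\
\vtau_1+\vtau_2+\vtau_3&=\vec 0&&\qquad\mbox{at each triple junction of }\Gamma(t),\label{flowb}
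\end{alignat}
\end{subequations}
with given initial grains $E_i(0)$. In (\ref{flow}), $v$ is the normal velocity, $\kappa$ is the
curvature, and $\vtau_1,\vtau_2,\vtau_3$ are the unit tangents leaving the junction. This is the model
of Mullins \cite{Mullins}. Equation (\ref{flowa}) is also the unforced case of the law
$v=\kappa+f(w)$ for diffusion induced grain boundary motion, whose approximation for one closed curve
was analysed by Barrett, Deckelnick and Styles \cite{BDS}. A smooth network has a classical evolution
for a short time \cite{BR}. After that, edges collapse, and grains exchange neighbours or disappear;
see \cite{MNPS,INS}. It is through these topological changes that a polycrystal coarsens.

Front tracking methods move a polygonal network and alter its connectivity when such an event occurs.
They have long been used for (\ref{flow}); see for example \cite{Evolver,KLT,LMS}. To move the curves
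one may discretise, for a parametrisation $\vx$ with arclength $s$ and unit normal $\vnu$, the equation
\begin{equation}\label{alpha}
\alpha\,\vx_t+(1-\alpha)\,(\vx_t\cdot\vnu)\,\vnu=\vx_{ss}.
\end{equation}
The value $\alpha=1$ leads to the scheme of Dziuk \cite{Dziuk90,Dziuk94}, and $\alpha=0$ to that of
Barrett, Garcke and N\"urnberg \cite{BGN}. The weighted left-hand side is the one used in
\cite{EF,BDS}. We keep $\vx_{ss}$ on the right, so that the length decreases and (\ref{flowb}) is the
natural boundary condition.

The error analysis of parametric schemes is well developed for smooth solutions. We mention
\cite{Dziuk94,EF,BDS}, the analysis of a regularised triod problem by Pozzi and Stinner \cite{PS}, and
the recent convergence proofs of Rao \cite{Rao} and Li \cite{Li} for the scheme of \cite{BGN} on closed
curves. These results compare the approximation with a smooth nondegenerate parametrisation, so they
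cannot pass the first topological change. For threshold dynamics \cite{EO} and for the vectorial
Allen--Cahn equation, convergence to weak solutions for all times was shown in \cite{LO,LO2,LS} under
the unverified hypothesis that the approximate energies converge. Unconditional existence of weak
solutions is due to Kim and Tonegawa \cite{KT,KT2} and to Stuvard and Tonegawa \cite{ST}, building on
Brakke \cite{Brakke}. Their construction alternates a near-optimal Lipschitz deformation with motion by
a mollified curvature. It is an existence proof and not a numerical method.

We prove that a finite element front tracking method converges through all topological changes, with no
hypothesis on the solution and none on the convergence of the energies. The limit belongs to the
solution class of \cite{KT,ST} and satisfies the angle condition found in \cite{KT2}. To our knowledge,
this is the first convergence theorem for a front tracking method for (\ref{flow}) that reaches beyond
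a topological change. Elements may become arbitrarily short, the time step is not restricted by the mesh
size, and $\alpha$ may tend to zero. Apart from the angle condition, the result holds for any rule of
surgery whose moves are local and shorten the network by a fixed fraction. Past the first singular time
we obtain convergence of subsequences only, without a rate, and we do not treat the forcing $f(w)$.

The main obstacle is that the linear finite element step gives no bound on the first variation of the
polygon, because it does not control the directions of very short elements. What it does give is an
exact balance of forces for the vector $\vT=\vX_s$, where $\vX$ is the new position. This vector is close
to the unit tangent in $L^2$. We show that these two facts force the limit to have integer multiplicity.
They also allow us to carry the $120^\circ$ condition from the scale of the surgery to the macroscopic
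scale without accumulating errors. Several other ingredients are borrowed. The alternation of a
curvature step with local shortening, and the plan of deriving angles from minimality at a small scale,
come from \cite{Brakke,KT,KT2}. The passage to the limit in Brakke's inequality follows
\cite{Ilmanen}, and the identification of the velocity of the grains follows \cite{MR,ST}.

Section \ref{sec:2} contains the weak formulation and the scheme, and ends with the main result. The
proof occupies Section \ref{sec:3}, and Section \ref{sec:4} lists what remains open.

As for notation, $B_r(x)$ is an open ball, $B_r=B_r(0)$, and $\Ha^j$ is the $j$-dimensional Hausdorff
measure. Measures and varifolds converge in duality with compactly supported continuous functions. We
use \cite{Simon} for standard facts on varifolds and sets of finite perimeter. Constants $C$ may depend
on the initial length, on a final time and on a test function, but not on the discretisation parameters.

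\setcounter{equation}{0}
\section{Weak formulation and finite element approximation} \label{sec:2}

A {\em partition} is a function $\chi=(\chi_1,\dots,\chi_N)$ on $\bR^2$ whose values are standard unit
vectors of $\bR^N$, with $\chi_1,\dots,\chi_{N-1}\in BV(\bR^2)$. Points of $E_i=\{\chi_i=1\}$ carry the
{\em label} $i$. We write $\vec n_i$ for the outer normal on the reduced boundary $\partial^*E_i$, and
$\mu_\chi=\frac12\sum_i|D\chi_i|$ for the length measure of the interfaces.

A Radon measure $\mu$ is {\em integral} if it is $\Ha^1$ on a countably rectifiable set, weighted with
an integer multiplicity. It has a unit tangent $\vtau$ almost everywhere, and we identify it with the
associated varifold. It has {\em curvature} $\vH\in[L^2(\mu)]^2$ if
\[
\int\vtau\cdot(\nabla\vxi)\,\vtau\dd\mu=-\int\vH\cdot\vxi\dd\mu
\qquad\forall\ \vxi\in[C^1_c(\bR^2)]^2.
\]
In that case $\vH\cdot\vtau=0$ almost everywhere \cite[Chapter 5]{Brakke}. By the monotonicity formula,
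the dilations of $\mu$ about any point of its support subconverge to a {\em tangent cone}. This is a
finite union of half-lines with integer multiplicities, whose weighted directions sum to zero.

\begin{definition}\label{weak}
Let $\chi^{\rm in}$ be a partition. For Radon measures $\mu_t$ and partitions $\chi(t)$, $t\ge0$, with
$\chi(0)=\chi^{\rm in}$ and $\mu_0=\mu_{\chi^{\rm in}}$, we consider the following properties.

{\rm (W1)} For almost all $t$ the measure $\mu_t$ is integral and has a curvature $\vH$. Moreover,
\begin{subequations}
\begin{align}
\mu_{t''}(\bR^2)+\int_0^{t''}\!\!\int|\vH|^2\dd\mu_t\dt&\le\mu_0(\bR^2),\label{energy}\\
\Big[\int\phi\dd\mu_t\Big]_{t'}^{t''}&\le\int_{t'}^{t''}\!\!\int
\big(\phi_t-\phi\,|\vH|^2+\nabla\phi\cdot\vH\big)\dd\mu_t\dt\label{brakke}
\end{align}
\end{subequations}
for all $0\le t'<t''$ and all nonnegative $\phi\in C^2_c(\bR^2\times[0,\infty))$.

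{\rm (W2)} The map $t\mapsto\chi(t)$ is continuous in $L^1$, and $\mu_{\chi(t)}\le\mu_t$. For all $i$,
all $0\le t'<t''$ and all $\phi\in C^1_c(\bR^2\times[0,\infty))$,
\begin{equation}\label{transport}
\Big[\int_{E_i(t)}\phi\dd x\Big]_{t'}^{t''}=\int_{t'}^{t''}\Big(\int_{E_i(t)}\phi_t\dd x
+\int_{\partial^*E_i(t)}\phi\,\vH\cdot\vec n_i\dd\Ha^1\Big)\dt.
\end{equation}

{\rm (W3)} For almost all $t$, the angles between the half-lines of every tangent cone of $\mu_t$ are
multiples of $\frac\pi3$.
\end{definition}

Property (W1) says that $\mu_t$ is a Brakke flow. Property (W2) says that the grains move according to
(\ref{flowa}), and in particular that no grain vanishes suddenly. Property (W3) excludes, for instance, a
persisting right-angled crossing, which the first two properties allow.

We turn to the discretisation. A partition is {\em polygonal} if it is locally constant outside a finite
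union of segments. Its {\em network} $\Gamma$ is the union of the segments that separate different
labels. A {\em mesh} divides $\Gamma$ into finitely many elements $\sigma$ of length $|\sigma|\le h$, any
two of which meet at most in a common vertex. Each element has a unit tangent $\vtau$, with an arbitrary
orientation, and a unit normal $\vnu$. Let $S^h(\Gamma)$ be the space of continuous functions on $\Gamma$
that are affine on each element. The lumped inner product is
\[
(\vec\eta,\vxi)^h=\sum_\sigma\frac{|\sigma|}2\sum_{p\in\partial\sigma}
\vec\eta|_\sigma(p)\cdot\vxi|_\sigma(p).
\]

Fix $h,\Delta t,\alpha,\delta\in(0,1]$ and put $t_n=n\,\Delta t$. Given a polygonal partition $\chi^n$ and
a mesh on its network $\Gamma^n$, we compute $\chi^{n+1}$ in three steps.

{\em Step 1: motion.} Find $\vV\in[S^h(\Gamma^n)]^2$ such that $\vX=\vec{\rm id}+\Delta t\,\vV$ satisfies
\begin{equation}\label{fem}
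\big(\alpha\,\vV+(1-\alpha)\,(\vV\cdot\vnu)\,\vnu,\vxi\big)^h+\int_{\Gamma^n}\vX_s\cdot\vxi_s\ds=0
\qquad\forall\ \vxi\in[S^h(\Gamma^n)]^2.
\end{equation}
This linear system is symmetric and positive definite, so it has a unique solution.

{\em Step 2: removal of overlaps.} For $i<N$ let $\omega_i$ be the winding number of the image under $\vX$
of the oriented boundary of $E_i^n$, and let $\omega_N=1-\sum_{i<N}\omega_i$. On a component of
$\bR^2\setminus\vX(\Gamma^n)$ where $(\omega_1,\dots,\omega_N)$ is the $i$th unit vector, assign the label
$i$. On each remaining component assign one label, by any rule. If no collision has occurred, this is
simply the moved partition.

{\em Step 3: surgery and remeshing.} A {\em move} replaces the partition by another polygonal partition
that agrees with it outside a closed disc of radius $r\le\delta$. Let $a$ and $b$ be the lengths of the
old and the new network in this disc. We call the move {\em gainful} if $b\le0.99\,a$, and we define its
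{\em cost} as $r\,(a+b)+(b-a)_+$. Perform finitely many moves. Gainful moves are unrestricted. All other
moves, such as mesh coarsening, are allowed as long as their total cost over the whole computation is at
most $\delta$. Call the result $\chi^{n+1}$, and choose any mesh on its network.

No move is needed for (W1) and (W2). For (W3) we use the following {\em standard moves}, which involve a
further parameter $\rho\in(0,\delta)$. For $p\in\rho\,\mathbb Z^2$ and an integer $j\ge0$ with
$2^{j+1}\rho\le\delta$, consider the circles about $p$ with radius $r\in(2^j\rho,2^{j+1}\rho)$ that are
transversal to the network and avoid its corners. Select one with the least number $m$ of intersection
points. We call its interior a {\em test disc}. The $m$ points divide the circle into labelled arcs, and we
extend these labels to the disc in two ways.
\begin{itemize}
\item {\em Ring.} Join consecutive points by chords and give the inner polygon any label. Then
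$b\le2\pi r$.
\item {\em Star.} Join the points to $p$, so that $b\le mr$. If $m\ge4$, two adjacent radii enclose an
angle $\beta\le\frac\pi2$. Replace them by the Steiner tree of their three end points, which has length
$2r\sin(\frac\beta2+\frac\pi6)$. Then $b\le(m-0.068)\,r$.
\end{itemize}
The scheme {\em uses the standard moves} if Step 3 ends by applying them for as long as one of them is
gainful in a test disc with $a\ge r$. Each application shortens the network by at least $\rho/100$, so
this procedure terminates. The star performs the exchange of neighbours and the splitting of junctions of
higher order, and both moves delete small grains.

We consider a sequence of computations, indexed by $k$, and usually suppress the index on the parameters.
We assume that
\begin{subequations}
\begin{align}
&\delta\to0,\qquad\frac{h^2+\Delta t}\alpha\to0,\label{par1}\\
&\chi^0\to\chi^{\rm in}\ \mbox{ in }L^1,\qquad\Ha^1(\Gamma^0)\to\mu_{\chi^{\rm in}}(\bR^2).\label{init}
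\end{align}
\end{subequations}
Polygonal interpolation of a piecewise smooth network satisfies (\ref{init}); for general partitions see
\cite{BCG}. We write $\chi_k(t)=\chi^n$ and $\Gamma_k(t)=\Gamma^n$ for $t\in[t_n,t_{n+1})$. Our main
result is the following.

\begin{theorem}\label{main}
Let $\chi^{\rm in}$ be any partition, and assume {\rm(\ref{par1})} and {\rm(\ref{init})}. Every subsequence
of the computations has a further subsequence along which
\begin{equation}\label{conv}
\chi_k(t)\to\chi(t)\ \mbox{ in }L^1_{\rm loc},\qquad\Ha^1|_{\Gamma_k(t)}\to\mu_t
\qquad\mbox{for every }t\ge0.
\end{equation}
Every such limit satisfies {\rm(W1)} and {\rm(W2)}. It also satisfies {\rm(W3)} if the scheme uses the
standard moves and
\begin{equation}\label{par2}
\rho/\delta\to0,\qquad\Delta t/\rho^2\to0.
\end{equation}
\end{theorem}

One admissible choice is $\Delta t=h^2$, $\alpha\in[h,1]$, $\rho=h^{2/3}$ and $\delta=h^{1/3}$.

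\begin{corollary}\label{cor}
Assume {\rm(\ref{par1})} and {\rm(\ref{init})}. Suppose that {\rm(\ref{flow})} has a strong solution
$\bar\chi$ on $[0,t^\star]$, in the sense of {\rm\cite{FHLS}}, with $\bar\chi(0)=\chi^{\rm in}$. Then
{\rm(\ref{conv})} holds on $[0,t^\star]$ for the whole sequence, with $\chi=\bar\chi$ and
$\mu_t=\mu_{\bar\chi(t)}$.
\end{corollary}

\setcounter{equation}{0}
\section{Convergence analysis} \label{sec:3}

On $\Gamma^n$ we define the {\em tension} and the discrete curvature by
\[
\vT=\vX_s,\qquad\vH^n=\alpha\,\vV+(1-\alpha)\,(\vV\cdot\vnu)\,\vnu.
\]
The tension is constant on each element and changes sign with the orientation. We have
\begin{equation}\label{basic}
\vT-\vtau=\Delta t\,\vV_s,\qquad\vH^n\cdot\vnu=\vV\cdot\vnu,\qquad
\vH^n\cdot\vV\ge\max\{|\vH^n|^2,\alpha\,|\vV|^2\}.
\end{equation}
For $t\in[t_n,t_{n+1})$ we set $\vH_k(t)=\vH^n$ and
\[
Q_k(t)=(\vH^n,\vV)^h+\frac1{\Delta t}\int_{\Gamma^n}|\vT-\vtau|^2\ds.
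\]
Finally, let $\epsilon=\delta+(h+\Delta t^{1/2})\,\alpha^{-1/2}$. It tends to zero by (\ref{par1}), and we
may assume $\epsilon\le1$.

\subsection{Discrete estimates}

The first lemma is the usual stability estimate for (\ref{fem}), cf.\ \cite{BGN}, with the numerical
dissipation retained.

\begin{lemma}\label{stab}
For every $m\ge0$,
\begin{equation}\label{stab1}
\Ha^1(\Gamma^m)+\sum_{n<m}\Big(\Delta t\,(\vH^n,\vV)^h+\frac12\int_{\Gamma^n}|\vT-\vtau|^2\ds\Big)
\le\Ha^1(\Gamma^0)+\delta.
\end{equation}
In particular $\int_0^\infty Q_k\dt\le C$. The total cost of all moves is at most $C\delta$.
\end{lemma}

\begin{proof}
Choose $\vxi=\Delta t\,\vV$ in (\ref{fem}) and use
\begin{equation}\label{elem}
\vT\cdot(\vT-\vtau)=\tfrac12\,(|\vT|^2-1)+\tfrac12\,|\vT-\vtau|^2\ge|\vT|-1+\tfrac12\,|\vT-\vtau|^2.
\end{equation}
The integral of $|\vT|$ over $\Gamma^n$ is the total length of the moved elements. The network produced by
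Step 2 is contained in their union. The moves that are not gainful add at most $\delta$ to the length
altogether. This proves (\ref{stab1}). It also shows that the sum of $a-b$ over all gainful moves is at
most $\Ha^1(\Gamma^0)+\delta$. A gainful move costs at most $2\delta a\le200\,\delta\,(a-b)$, which gives
the last claim.
\end{proof}

\begin{lemma}\label{local}
Let $t_l\le t_m\le t^\star$, and let $\phi\ge0$ be a function on $\bR^2\times[0,t^\star]$ that is bounded
together with its derivatives up to second order. Then
\begin{align}
&\int_{\Gamma^m}\phi(\cdot,t_m)\ds-\int_{\Gamma^l}\phi(\cdot,t_l)\ds\label{dbrakke}\\
&\qquad\le\int_{t_l}^{t_m}\!\!\int_{\Gamma_k(t)}
\big(\phi_t-\phi\,|\vH_k|^2+(\nabla\phi\cdot\vnu)\,(\vH_k\cdot\vnu)\big)\ds\dt+C\epsilon,\nonumber\\
&\sum_{n=l}^{m-1}\int\phi(\cdot,t_{n+1})\,|\chi_i^{n+1}-\chi_i^n|\dd x
\le\int_{t_l}^{t_m}\!\!\int_{\Gamma_k(t)}\phi\,|\vH_k|\ds\dt+C\epsilon.\label{dphase}
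\end{align}
\end{lemma}

\begin{proof}
For an element $\sigma$ of $\Gamma^n$, oriented from $p$ to $q$, put
\[
|\vV|_\sigma=|\vV(p)|+|\vV(q)|,\qquad
R_\sigma=|\vV|_\sigma\,\big(h+|\vT-\vtau|+\Delta t\,|\vV|_\sigma\big).
\]
By (\ref{basic}) we have $\sum_\sigma|\sigma|\,|\vV|_\sigma^2\le4\,Q_k/\alpha$. Lemma \ref{stab} and the
Cauchy--Schwarz inequality therefore give
\begin{equation}\label{rem}
\sum_{n<m}\Delta t\sum_\sigma|\sigma|\,R_\sigma
\le C\,\Big(\frac{h+\Delta t^{1/2}}{\alpha^{1/2}}+\frac{\Delta t}\alpha\Big)\le C\epsilon.
\end{equation}

Consider one time step. Write $\phi$ for $\phi(\cdot,t_{n+1})$, and let
$\phi_\sigma=\frac12(\phi(p)+\phi(q))$. Note that $||\vT|-1|\le|\vT-\vtau|$ and
$|\sigma|\,|\vT-\vtau|\le\Delta t\,|\vV|_\sigma$. Taylor expansion then yields
\begin{align*}
\int_{\vX(\sigma)}\phi\ds-\int_\sigma\phi\ds
&=(|\vT|-1)\int_\sigma\phi\circ\vX\ds+\int_\sigma(\phi\circ\vX-\phi)\ds\\
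&=(|\vT|-1)\,|\sigma|\,\phi_\sigma+\Delta t\int_\sigma\nabla\phi\cdot\vV\ds+O(\Delta t\,|\sigma|\,R_\sigma).
\end{align*}
By (\ref{elem}), the first term in the last line is at most $\Delta t$ times
\begin{align*}
\phi_\sigma\,\vT\cdot\big(\vV(q)-\vV(p)\big)
&=\vT\cdot\big[\phi\,\vV\big]_p^q-\big(\phi(q)-\phi(p)\big)\,\vT\cdot\tfrac12\big(\vV(p)+\vV(q)\big)\\
&=\vT\cdot\big[\phi\,\vV\big]_p^q-\int_\sigma(\nabla\phi\cdot\vtau)\,(\vV\cdot\vtau)\ds+O(|\sigma|\,R_\sigma).
\end{align*}
We sum over $\sigma$ and test (\ref{fem}) with the interpolant of $\phi\,\vV$. This gives
\begin{align*}
\sum_\sigma\int_{\vX(\sigma)}\phi\ds-\int_{\Gamma^n}\phi\ds
&\le-\Delta t\,(\phi\,\vH^n,\vV)^h+\Delta t\int_{\Gamma^n}(\nabla\phi\cdot\vnu)\,(\vH^n\cdot\vnu)\ds\\
&\qquad+C\,\Delta t\sum_\sigma|\sigma|\,R_\sigma.
\end{align*}
Since $|\vH^n|^2$ is convex on each element, (\ref{basic}) implies
$(\phi\,\vH^n,\vV)^h\ge\int_{\Gamma^n}\phi\,|\vH^n|^2\ds-C\,h\,Q_k$. Step 2 does not increase the integral
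of $\phi$. A move increases it by at most $C$ times the cost of the move. Replacing $\phi(\cdot,t_{n+1})$
by $\phi(\cdot,t)$, $t\in[t_n,t_{n+1})$, on the right-hand side causes a total error $O(\Delta t)$. Summing
over $n$ and using (\ref{rem}) and Lemma \ref{stab}, we obtain (\ref{dbrakke}).

Winding numbers, and hence labels, can change in Steps 1 and 2 only in the image of the map
\[
\Gamma^n\times[0,1]\ni(x,\theta)\mapsto x+\theta\,\Delta t\,\vV(x).
\]
Its Jacobian is at most $\Delta t\,(|\vV\cdot\vnu|+|\vT-\vtau|\,|\vV|)$ in modulus. The integral of $\phi$
over the image is therefore at most
\[
\Delta t\int_{\Gamma^n}\phi\,|\vH^n|\ds+C\,\Delta t\sum_\sigma|\sigma|\,R_\sigma.
\]
A move changes the labels on a set of perimeter at most $a+b$ that lies in a disc of radius $r$. By the
divergence theorem this set has area at most $\frac12r\,(a+b)$. Summation proves (\ref{dphase}).
\end{proof}

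\subsection{Networks under tension}

Let $\Gamma$ be a meshed network with a vector $\vT$ on each oriented element. At a vertex $p$, let $\vF_p$
be the sum of the vectors $\vT$ of the adjacent elements, oriented away from $p$. The {\em force} $\vF$ is
the vector measure with atoms $\vF_p$. If $\vxi$ is Lipschitz on $\Gamma$, then
\begin{equation}\label{balance1}
\int_\Gamma\vT\cdot\vxi_s\ds=-\int\vxi\cdot\dd\vF.
\end{equation}
If the boundary of an open set $D$ crosses $\Gamma$ transversally and avoids the vertices, then
\begin{equation}\label{balance2}
\sum_{y\in\Gamma\cap\partial D}\vT(y)=\vF(D),\qquad\mbox{with the elements oriented out of }D.
\end{equation}
Both $\vT$ and the atoms $\vF_p$ are left unchanged when we dilate $\Gamma$. For the networks of the scheme,
(\ref{fem}) says that
\begin{equation}\label{force}
\int\vxi\cdot\dd\vF=(\vH^n,\vxi)^h.
\end{equation}
The next lemma replaces Allard's compactness theorem \cite{Allard}, which does not apply because the first
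variations of the networks need not be bounded.

\begin{lemma}\label{compact}
Let $U\subset\bR^2$ be open. Let $\Gamma_k$ be networks under tension such that, in $U$, the associated
varifolds converge to a varifold $\cV$, the measures $|\vF_k|$ converge to a Radon measure $\lambda$, and
$\int_{\Gamma_k}|\vT-\vtau|\ds\to0$ on compact sets.

{\rm (a)} Suppose that $\lambda=0$ and that $\cV$ is $\theta$ times the $x_1$-axis, $\theta>0$, near a closed
rectangle $I\times[-c,c]\subset U$. Then the number of points of $\Gamma_k$ on $\{x_1\}\times(-c,c)$, as a
function of $x_1$, converges to $\theta$ in $L^1(I)$.

{\rm (b)} The varifold $\cV$ is integral, the forces $\vF_k$ converge, and the first variation of $\cV$ is
$-\lim\vF_k$.
\end{lemma}

\begin{proof}
(a) The length of $\Gamma_k$ in $I\times\{\frac c2\le|x_2|\le c\}$ tends to zero. So there are
$c_k\in(\frac c2,c)$ such that $\Gamma_k$ misses $I\times\{\pm c_k\}$, and it suffices to consider the number
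$\#_k(x_1)$ of points on $\{x_1\}\times(-c_k,c_k)$. Let $\Phi_k(x_1)$ be the sum of the first components of
$\vT$ over these points, with the elements oriented from left to right. By (\ref{balance2}), the essential
oscillation of $\Phi_k$ tends to zero. Denote by $\tau_1$ the first component of $\vtau$. The coarea formula
and varifold convergence give
\[
\int_I|\Phi_k-\#_k|\dd x_1\le\int\big(|\vT-\vtau|+1-|\tau_1|\big)\ds\to0,\qquad
\int_I\#_k\dd x_1=\int|\tau_1|\ds\to\theta\,|I|,
\]
where the arclength integrals extend over $\Gamma_k\cap(I\times(-c_k,c_k))$. The claim follows.

(b) The statement on the first variation follows from (\ref{balance1}), because $\vT$ may be replaced by
$\vtau$ in the limit. Let $\mu$ be the weight of $\cV$. For $\mu$-almost every $x\in{\rm supp}\,\mu$ there is
a constant $C_x$ such that $\lambda(\overline{B_r(x)})\le C_x\,\mu(\overline{B_r(x)})$ for all small $r$. We
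claim that
\begin{equation}\label{lower}
\mu(\overline{B_{2r}(x)})\ge r/2\qquad\mbox{for such $x$ and all small }r.
\end{equation}
Suppose not. For large $k$, the radii $s\in(r,2r)$ with $\Gamma_k\cap\partial B_s(x)=\emptyset$ then form a
set of measure at least $r/2$. Hence some $s$ with $\mu(\partial B_s(x))=0$ has this property for infinitely
many $k$. In (\ref{balance1}) take $\vxi(y)=y-x$ inside $B_s(x)$ and $\vxi=\vec0$ outside. In the limit,
\[
0<\mu(B_s(x))\le s\,\lambda(\overline{B_s(x)})\le C_x\,s\,\mu(B_s(x)),
\]
which is false for small $r$. This proves (\ref{lower}).

A varifold with locally bounded first variation and positive density almost everywhere is rectifiable
\cite[5.5]{Allard}. So at $\mu$-almost every $x$ the dilations of $\cV$ converge to a line with some
multiplicity $\theta>0$, and $\lambda(B_r(x))\to0$ as $r\to0$. Choose $r_k\to0$ slowly enough. Then
$(\Gamma_k-x)/r_k$ converges to this line, and its force and its integral of $|\vT-\vtau|$ tend to zero
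locally. By (a), $\theta$ is an $L^1$-limit of integer-valued functions, and hence an integer.
\end{proof}

\subsection{The curve equation}\label{sec:curve}

Let $\phi\in C^2_c(\bR^2)$ be nonnegative. Then $|\nabla\phi|^2\le C\phi$, and (\ref{dbrakke}) shows that
$t\mapsto\int_{\Gamma_k(t)}\phi\ds-Ct$ is nonincreasing up to an error that tends to zero, locally uniformly
in time. Helly's selection argument, applied to a countable dense family of such $\phi$, gives a subsequence
with $\Ha^1|_{\Gamma_k(t)}\to\mu_t$ for every $t\ge0$.

The partitions $\chi_k(t)$ have bounded perimeter. By (\ref{dphase}) with $\phi=1$,
\[
\int|\chi_k(t'')-\chi_k(t')|\dd x\le C\,|t''-t'|^{1/2}+C\epsilon.
\]
A further subsequence therefore satisfies (\ref{conv}), and $\chi$ is H\"older continuous in time with values
in $L^1$. Lower semicontinuity gives $\mu_{\chi(t)}\le\mu_t$. By (\ref{init}), equality holds at $t=0$.

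Fix a time $t$ and a subsequence along which $Q_k(t)$ is bounded. By Lemma \ref{stab} and Fatou's lemma, such
a subsequence exists for almost every $t$. Along it,
\begin{equation}\label{good}
\int_{\Gamma_k(t)}|\vT-\vtau|\ds\le C\,\Delta t^{1/2},\qquad
\int\psi\dd|\vF_k|\le C\,\big((\psi,\psi)^h\big)^{1/2}\quad\forall\ \psi\in C_c(\bR^2),
\end{equation}
with constants depending on $t$. By Lemma \ref{compact}, every varifold limit of $\Gamma_k(t)$ is integral.
It is therefore determined by its weight $\mu_t$.

The fields $\vH_k$ are bounded in $L^2(\Gamma_k(t))$. Regard them as functions of position and tangent line.
After multiplication by the varifolds they subconverge to a square integrable multiple of the limit varifold.
Since the limit is rectifiable, this multiple is a function of position alone. We have
$(\vH_k,\vxi)^h-\int_{\Gamma_k(t)}\vH_k\cdot\vxi\ds\to0$ for $\vxi\in[C_c^1(\bR^2)]^2$. So (\ref{force}) and
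Lemma \ref{compact} identify this function as the curvature $\vH$ of $\mu_t$. Consequently, for nonnegative
$\phi$ and along the chosen subsequence,
\begin{subequations}\label{lsc}
\begin{align}
\int\phi\,|\vH|^2\dd\mu_t&\le\liminf\int_{\Gamma_k(t)}\phi\,|\vH_k|^2\ds,\\
\int\nabla\phi\cdot\vH\dd\mu_t&=\lim\int_{\Gamma_k(t)}(\nabla\phi\cdot\vnu)\,(\vH_k\cdot\vnu)\ds.
\end{align}
\end{subequations}
In the second line we used that $\vH$ is normal.

Let $b_k(t)$ and $b(t)$ be the inner integrals on the right-hand sides of (\ref{dbrakke}) and (\ref{brakke}).
Then $b_k\le C$. Fix $\vartheta>0$. If $\limsup\,(b_k(t)-\vartheta\,Q_k(t))$ is finite, then $Q_k(t)$ is
bounded along a subsequence that attains it. By (\ref{lsc}) we thus have
\[
\limsup\,\big(b_k(t)-\vartheta\,Q_k(t)\big)\le b(t)\qquad\mbox{for almost every }t.
\]
Apply (\ref{dbrakke}) with $t'\in[t_l,t_{l+1})$ and $t''\in[t_m,t_{m+1})$. Fatou's lemma and
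$\int Q_k\dt\le C$ give (\ref{brakke}) up to an error $C\vartheta$, and we let $\vartheta\to0$. The same
argument applied to (\ref{stab1}) gives (\ref{energy}). This proves (W1).

\subsection{The grain equation}

It remains to prove (\ref{transport}) in order to obtain (W2). Let $\dd\mu=\dd\mu_t\dt$, and regard $\chi_i$
as a function on $\bR^2\times(0,\infty)$. Passing to the limit in (\ref{dphase}), we see that
$\partial_t\chi_i$ is a measure and that
\[
\int\phi\dd|\partial_t\chi_i|\le C\,\Big(\int\phi^2\dd\mu\Big)^{1/2}
\]
for smooth compactly supported $\phi\ge0$. Also $|\nabla\chi_i|\le C\mu$. Hence $\chi_i$ is locally of bounded
variation in space-time, and the total variation of its space-time gradient has the form $g\,\mu$. By De
Giorgi's structure theorem, $g\,\mu$ is $\Ha^2$ restricted to the reduced boundary $\Sigma$ of the space-time
grain.

By (\ref{brakke}), the distribution $\phi\mapsto\int(\phi_t+\nabla\phi\cdot\vH)\dd\mu$ is nonnegative. It is
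therefore a Radon measure $\mathfrak m$. At $\Ha^2$-almost every $z\in\Sigma$ the following hold: $z$ is a
Lebesgue point of $g$ and of $\vH$ with respect to $\mu$, $g(z)>0$, and $\mathfrak m(B_r(z))=O(r^2)$. At such a
point the dilations of $\mu$, normalised by $r^{-2}$, converge to $g(z)^{-1}\Ha^2|_P$, where $P$ is the tangent
plane of $\Sigma$ at $z$. We test $\mathfrak m$ with $r^{-1}\phi((\cdot-z)/r)$ and let $r\to0$. This gives
\[
\int_P\big(\phi_t+\nabla\phi\cdot\vH(z)\big)\dd\Ha^2=0\qquad\forall\ \phi\in C_c^\infty(\bR^3).
\]
So $(\vH(z),1)\in P$. In other words, $\partial_t\chi_i+\vH\cdot\nabla\chi_i=0$ as measures. Together with the
continuity of $\chi$ in time, this is (\ref{transport}).

\subsection{The angle condition}

Assume now (\ref{par2}) and that the standard moves are used. Fix $t>0$ and a subsequence along which $Q_k(t)$
is bounded, and write $\Gamma_k=\Gamma_k(t)$. We collect all errors in the measure
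\[
\gamma_k=|\vF_k|+\rho^{-1}\,|\vT-\vtau|\,\Ha^1|_{\Gamma_k}.
\]
By (\ref{good}) and (\ref{par2}), a subsequence of $\gamma_k$ converges to a measure that is absolutely
continuous with respect to $\mu_t$. This measure has no atoms. Therefore
\begin{equation}\label{noatom}
\gamma_k(B_{r_k}(x_k))\to0\qquad\mbox{whenever $x_k$ is bounded and }r_k\to0.
\end{equation}
We first identify the networks at the scale $\rho$. A {\em triod} consists of three half-lines that meet at
angles $\frac{2\pi}3$.

\begin{lemma}\label{micro}
Let $x_k$ be bounded. A subsequence of $(\Gamma_k-x_k)/\rho$ converges, as varifolds, to zero, to a line or to
a triod. In the last two cases the multiplicity is one.
\end{lemma}

\begin{proof}
We work in the dilated picture. In a test disc, either $a<r$ or the ring is not gainful. In both cases
$a\le6.35\,r$. Since $\rho/\delta\to0$, the lengths are locally bounded. By (\ref{noatom}) and Lemma
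\ref{compact}, a subsequence converges to a stationary integral varifold with weight $\bar\mu$. By
monotonicity, $\bar\mu(B_R(p))/R$ increases to a limit $\Theta$ as $R\to\infty$, and $\Theta$ does not depend on
$p$. The bound on $a$ gives $\Theta\le6.35$. Moreover, $\Theta$ is the number of half-lines of a tangent cone at
infinity, counted with multiplicity, so it is an integer.

Suppose that $\Theta\ge4$. Take $R=2^j$ large, and then $k$ large. Consider the test disc with radius
$r\in(R,2R)$ about a lattice point nearest to the origin. The length of the network in the annulus with radii
$R$ and $2R$ about this point is less than $(\Theta+1)\,R$. By the coarea formula and the choice of the test
circle, $m\le\Theta$. The star therefore has $b\le(\Theta-0.068)\,r$. On the other hand, $a/r$ is as close to
$\Theta$ as we wish. Since $0.068/\Theta>0.01$, the star is gainful and $a\ge r$. This contradicts the end of
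Step 3. Hence $\Theta\le3$.

A stationary integral one-dimensional varifold is locally a finite union of segments \cite{AA}. If some point
has density at least $\frac32$, then equality holds in the monotonicity formula. In that case $\bar\mu$ is a cone
about this point with three half-lines, and thus a triod. Otherwise $\bar\mu$ is a union of disjoint lines with
multiplicity one, and there is at most one of them.
\end{proof}

We identify $\bR^2$ with $\mathbb C$. The sixth power $\vtau^{\,6}$ does not depend on the orientation, and it
is constant on a line or a triod. The next lemma shows that it varies slowly along $\Gamma_k$. The essential
point is that the error in (\ref{q1}) can be summed. Fix $x_0\in\bR^2$, and let $\Gamma_k'$ be the set of points
of $\Gamma_k\cap B_1(x_0)$ that lie on a component of $\Gamma_k$ of diameter at least $\rho$.

\begin{lemma}\label{class}
For large $k$ there are functions $q_k:\Gamma_k'\to\mathbb C$ such that
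\begin{subequations}
\begin{align}
&|q_k(x)-q_k(x')|\le C\,\gamma_k(B_{3\rho}(x))\qquad\mbox{if }|x-x'|\le\rho/2,\label{q1}\\
&\sup_{x\in\Gamma_k'}\ \frac1\rho\int_{\Gamma_k\cap B_\rho(x)}|\vtau^{\,6}-q_k(x)|\ds\to0.\label{q2}
\end{align}
\end{subequations}
\end{lemma}

\begin{proof}
For $x\in\Gamma_k'$, the network has length at least $s$ in $B_s(x)$ whenever $s\le\rho/2$. So if
$x_k\in\Gamma_k'$, the limit in Lemma \ref{micro} is a line or a triod that contains the origin. Since the
sequence $x_k$ is arbitrary, the following choices can be made for all $x\in\Gamma_k'$ at once when $k$ is
large. We abbreviate $\gamma=\gamma_k(B_{3\rho}(x))$, which tends to zero uniformly in $x$ by (\ref{noatom}).

A circle centred on a line or a triod meets it in at most three points. By the coarea formula and varifold
convergence, the number of points of $\Gamma_k\cap\partial B_r(x)$ has mean value at most $3+o(1)$ over
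$r\in(\rho,2\rho)$. It is therefore at most three on a set of radii of measure at least $\rho/5$. Using the
coarea formula once more, we find a disc $D_x=B_r(x)$, $r\in(\rho,2\rho)$, whose boundary crosses $\Gamma_k$
transversally in at most three points. None of them is a vertex, and at each of them
\begin{equation}\label{cross}
|\vT-\vtau|\le C\,\gamma_k(B_{2\rho}(x)).
\end{equation}
By (\ref{balance2}), the outward unit tangents at these points have a sum of size $O(\gamma)$. Two such vectors
are opposite up to $O(\gamma)$, and three such vectors form angles $\frac{2\pi}3+O(\gamma)$. Hence the values of
$\vT^{\,6}$ at these points agree up to $O(\gamma)$. We let $q_k(x)$ be one of these values. The next step shows
that there is at least one such point.

In the limit configuration, follow an arm through the origin in the direction away from the junction. The lines
orthogonal to this arm at distances between $\frac18$ and $\frac14$ from the origin meet no other arm. By Lemma
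\ref{compact}(a) and the coarea formula, we can choose a corresponding line $\ell$ with the following properties.
It meets $\Gamma_k\cap B_{3\rho}(x)$ in exactly one point $z$. This point lies in $B_{\rho/2}(x)$ and is not a
vertex. At $z$ we have $|\vT-\vtau|\le C\gamma$, and $\vtau$ is parallel to the arm up to $o(1)$.

Let $x'\in\Gamma_k'$ with $|x-x'|\le\rho/2$, where $x'=x$ is allowed. Then $z\in D_{x'}\subset B_{3\rho}(x)$. The
line $\ell$ cuts $D_{x'}$ into two parts. The boundary of one of them contains at most one point of
$\Gamma_k\cap\partial D_{x'}$. Apply (\ref{balance2}) to this part. As $|\vT(z)|\to1$, there must be exactly one
such point $y$, and $\vT(y)=\pm\vT(z)+O(\gamma)$. In view of (\ref{cross}) for $x'$, it follows that
\[
q_k(x')=\vT(z)^6+O(\gamma).
\]
Comparing $x'$ with $x$ proves (\ref{q1}). The same relation shows that $q_k(x)$ is close to the constant value of
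$\vtau^{\,6}$ on the limit configuration. Varifold convergence now gives (\ref{q2}).
\end{proof}

We can now prove (W3). Let $\cC$ be a tangent cone of $\mu_t$ at $x_0$. By a diagonal argument there are
$r_k\to0$ with $\rho/r_k\to0$ such that $\widetilde\Gamma_k=(\Gamma_k-x_0)/r_k$ converges to $\cC$. By
(\ref{noatom}), $\gamma_k(B_{3r_k}(x_0))\to0$. So both the force and the integral of $|\vT-\vtau|$ of
$\widetilde\Gamma_k$ tend to zero in $B_3$.

Consider the components of $\widetilde\Gamma_k\cap\overline{B_2}$. Those that do not reach $\partial B_2$ have
total length tending to zero. This follows from (\ref{balance1}), with $\vxi(y)=y$ on these components and
$\vxi=\vec0$ elsewhere. Those that reach $\partial B_2$ and meet $B_1$ have length at least one, so their number
is bounded. Passing to a subsequence, we denote them by $K_k^1,\dots,K_k^J$.

By Lemma \ref{compact}, we may assume that each $K_k^j$ converges in $B_2$ to a nonzero stationary integral
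varifold $\cC^j\le\cC$. By the constancy theorem, $\cC^j$ has constant multiplicity on each half-line of $\cC$.
Being stationary at the origin, it is not contained in an open half-plane. Every half-line of $\cC$ belongs to some
$\cC^j$. Since $K_k^j$ is connected, it also converges in the Hausdorff distance to the closure of the support of
$\cC^j$ in $B_2$.

We show that $\vtau^{\,6}$ is constant on each $\cC^j$. Undo the dilation, and choose a maximal
$\frac\rho8$-separated subset of $K_k^j$. Any two of its points are joined by a chain of distinct points of the
subset, with steps of length at most $\rho/2$. The balls of radius $3\rho$ about these points have bounded overlap.
Summing (\ref{q1}) along the chain, we find that the oscillation of $q_k$ on the subset is at most
\[
C\,\gamma_k(B_{3r_k}(x_0))\to0.
\]
The subset has at most $C\,r_k/\rho$ points. Summing (\ref{q2}) over them shows that $\vtau^{\,6}$ differs from a
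constant by $o(1)$ in $L^1(K_k^j)$ in the dilated picture. So $\vtau^{\,6}$ has a constant value $q^j$ on $\cC^j$.

Suppose that $q^i\ne q^j$. Then $\cC^i$ and $\cC^j$ have no half-line in common. The open sectors between consecutive
half-lines of $\cC^i$ have angle at most $\pi$, so $\cC^j$ is not contained in one of them. Hence there are two
half-lines of $\cC^i$ and two of $\cC^j$ that alternate in cyclic order. Choose a path in $K_k^i$ that joins points
near the ends of the first pair, and extend it to $\partial B_2$ by segments of length $o(1)$. Do the same in $K_k^j$
for the second pair. The two paths lie in $\overline{B_2}$ and have alternating end points, so they intersect. By
Hausdorff convergence they do not intersect on the added segments. This contradicts $K_k^i\cap K_k^j=\emptyset$.

Thus $\vtau^{\,6}$ is constant on $\cC$, which is (W3). The proof of Theorem \ref{main} is complete.

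\subsection{Smooth solutions}

We prove Corollary \ref{cor}. We use the weak-strong uniqueness theorem of Fischer, Hensel, Laux and Simon for
varifold-BV solutions \cite{FHLS}. It states that if $(\mu_t,\chi)$ satisfies (W1) and (W2) and has the same initial
partition as a strong solution $\bar\chi$ on $[0,t^\star]$, then $\chi=\bar\chi$ on $[0,t^\star]$. This result is not
used anywhere else in the paper.

By Theorem \ref{main}, it applies to every limit of the scheme. By (\ref{transport}), $\vH$ is then the curvature
vector of the classical network, almost everywhere on that network. Comparing (\ref{energy}) with the energy identity
for $\bar\chi$ gives $\mu_t(\bR^2)\le\mu_{\bar\chi(t)}(\bR^2)$. Since $\mu_t\ge\mu_{\bar\chi(t)}$, the two measures
coincide. All subsequences thus have the same limit on $[0,t^\star]$, and the corollary follows.

\setcounter{equation}{0}
\section{Concluding remarks} \label{sec:4}

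Theorem \ref{main} does not say which weak solution is selected after a topological change. In general there is more
than one, since a right-angled crossing can be resolved in two ways. We have not proved uniqueness of the limit, or a
rate of convergence, through a generic exchange of neighbours. Nor have we excluded that $\mu_t$ has multiplicity larger
than one after the first singular time.

Each time step is a finite computation, but we have no a priori bound on the number of elements, and we report no
numerical experiments. Equality of the surface tensions is used in Step 2, where it guarantees that relabelling never
increases the energy. Unequal tensions require a new argument at that point. The same is true of the coupling to a
reaction-diffusion equation as in \cite{BDS}, where the concentration would have to be carried through the surgery.

\begin{thebibliography}{99}

\bibitem{Allard}
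{\sc W.~K. Allard}, {\em On the first variation of a varifold}, Ann. of Math., 95 (1972), pp.~417--491.

\bibitem{AA}
{\sc W.~K. Allard and F.~J. Almgren, Jr.}, {\em The structure of stationary one dimensional varifolds with positive
density}, Invent. Math., 34 (1976), pp.~83--97.

\bibitem{BDS}
{\sc J.~W. Barrett, K.~Deckelnick, and V.~Styles}, {\em Numerical analysis for a system coupling curve evolution to
reaction-diffusion on the curve}, arXiv:1607.01726, 2016.

\bibitem{BGN}
{\sc J.~W. Barrett, H.~Garcke, and R.~N\"urnberg}, {\em On the variational approximation of combined second and fourth
order geometric evolution equations}, SIAM J. Sci. Comput., 29 (2007), pp.~1006--1041.

\bibitem{BCG}
{\sc A.~Braides, S.~Conti, and A.~Garroni}, {\em Density of polyhedral partitions}, Calc. Var. Partial Differential
Equations, 56 (2017), art.~28.

\bibitem{Brakke}
{\sc K.~A. Brakke}, {\em The Motion of a Surface by its Mean Curvature}, Princeton University Press, 1978.

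\bibitem{Evolver}
{\sc K.~A. Brakke}, {\em The Surface Evolver}, Experiment. Math., 1 (1992), pp.~141--165.

\bibitem{BR}
{\sc L.~Bronsard and F.~Reitich}, {\em On three-phase boundary motion and the singular limit of a vector-valued
Ginzburg--Landau equation}, Arch. Ration. Mech. Anal., 124 (1993), pp.~355--379.

\bibitem{Dziuk90}
{\sc G.~Dziuk}, {\em An algorithm for evolutionary surfaces}, Numer. Math., 58 (1990), pp.~603--611.

\bibitem{Dziuk94}
{\sc G.~Dziuk}, {\em Convergence of a semi-discrete scheme for the curve shortening flow}, Math. Models Methods Appl.
Sci., 4 (1994), pp.~589--606.

\bibitem{EF}
{\sc C.~M. Elliott and H.~Fritz}, {\em On approximations of the curve shortening flow and of the mean curvature flow
based on the DeTurck trick}, IMA J. Numer. Anal., 37 (2017), pp.~543--603.

\bibitem{EO}
{\sc S.~Esedo\=glu and F.~Otto}, {\em Threshold dynamics for networks with arbitrary surface tensions}, Comm. Pure Appl.
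Math., 68 (2015), pp.~808--864.

\bibitem{FHLS}
{\sc J.~Fischer, S.~Hensel, T.~Laux, and T.~M. Simon}, {\em The local structure of the energy landscape in multiphase
mean curvature flow: weak-strong uniqueness and stability of evolutions}, arXiv:2003.05478, revised version.

\bibitem{Ilmanen}
{\sc T.~Ilmanen}, {\em Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math.
Soc., 108 (1994), no.~520.

\bibitem{INS}
{\sc T.~Ilmanen, A.~Neves, and F.~Schulze}, {\em On short time existence for the planar network flow}, J. Differential
Geom., 111 (2019), pp.~39--89.

\bibitem{KT}
{\sc L.~Kim and Y.~Tonegawa}, {\em On the mean curvature flow of grain boundaries}, Ann. Inst. Fourier, 67 (2017),
pp.~43--142.

\bibitem{KT2}
{\sc L.~Kim and Y.~Tonegawa}, {\em Existence and regularity theorems of one-dimensional Brakke flows}, Interfaces Free
Bound., 22 (2020), pp.~505--550.

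\bibitem{KLT}
{\sc D.~Kinderlehrer, I.~Livshits, and S.~Ta'asan}, {\em A variational approach to modeling and simulation of grain
growth}, SIAM J. Sci. Comput., 28 (2006), pp.~1694--1715.

\bibitem{LO}
{\sc T.~Laux and F.~Otto}, {\em Convergence of the thresholding scheme for multi-phase mean-curvature flow}, Calc. Var.
Partial Differential Equations, 55 (2016), art.~129.

\bibitem{LO2}
{\sc T.~Laux and F.~Otto}, {\em Brakke's inequality for the thresholding scheme}, Calc. Var. Partial Differential
Equations, 59 (2020), art.~39.

\bibitem{LS}
{\sc T.~Laux and T.~M. Simon}, {\em Convergence of the Allen--Cahn equation to multiphase mean curvature flow}, Comm.
Pure Appl. Math., 71 (2018), pp.~1597--1647.

\bibitem{LMS}
{\sc E.~A. Lazar, R.~D. MacPherson, and D.~J. Srolovitz}, {\em A more accurate two-dimensional grain growth algorithm},
Acta Mater., 58 (2010), pp.~364--372.

\bibitem{Li}
{\sc Y.~Li}, {\em Convergence of the original BGN method for mean curvature flow}, arXiv:2609.25402, 2026.

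\bibitem{MNPS}
{\sc C.~Mantegazza, M.~Novaga, A.~Pluda, and F.~Schulze}, {\em Evolution of networks with multiple junctions},
arXiv:1611.08254.

\bibitem{MR}
{\sc L.~Mugnai and M.~R\"oger}, {\em The Allen--Cahn action functional in higher dimensions}, Interfaces Free Bound., 10
(2008), pp.~45--78.

\bibitem{Mullins}
{\sc W.~W. Mullins}, {\em Two-dimensional motion of idealized grain boundaries}, J. Appl. Phys., 27 (1956),
pp.~900--904.

\bibitem{PS}
{\sc P.~Pozzi and B.~Stinner}, {\em On motion by curvature of a network with a triple junction}, SMAI J. Comput. Math.,
7 (2021), pp.~27--55.

\bibitem{Rao}
{\sc Q.~Rao}, {\em Tangential stability and fully discrete convergence of the classical BGN scheme for curve shortening
flow}, arXiv:2609.21868, 2026.

\bibitem{Simon}
{\sc L.~Simon}, {\em Lectures on Geometric Measure Theory}, Australian National University, Canberra, 1983.

\bibitem{ST}
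{\sc S.~Stuvard and Y.~Tonegawa}, {\em On the existence of canonical multi-phase Brakke flows}, Adv. Calc. Var., 17
(2024), pp.~33--78.

\end{thebibliography}

\end{document}
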